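# Glynn's formula is optimal: the tensor rank and product rank of the permanent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $n\times n$ permanent has tensor rank exactly $2^{n-1}$ over every field of characteristic other than two. For $n\ge3$, Glynn's formula is its only optimal decomposition, up to rescaling columns. In characteristic zero we also prove that any expression of the permanent as a sum of products of $n$ arbitrary linear forms has at least $(1-o(1))2^{n-1}$ terms. This determines the top fan-in of homogeneous depth-three circuits for the permanent asymptotically, closing the gap of order $\sqrt n$ left by Nisan and Wigderson. The method also proves Comon's conjecture for all monomials and determines the rank of tensor products of $W$-states.

## 1. Introduction

Let $\operatorname{per}_n=\sum_{\sigma\in S_n}x_{1\sigma(1)}\cdots x_{n\sigma(n)}$. Ryser [21] wrote it as a sum of $2^n-1$ products of linear forms. Glynn [11] reduced this to $2^{n-1}$ in characteristic other than two. With the columns rescaled by nonzero scalars $t_j$, his formula is

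$$
\operatorname{per}_n=\frac1{2^{n-1}t_1\cdots t_n}\sum_{\substack{\varepsilon\in\{\pm1\}^n\\ \varepsilon_1=1}}\varepsilon_1\cdots\varepsilon_n\prod_{i=1}^n\Big(\sum_{j=1}^n\varepsilon_jt_jx_{ij}\Big).\tag{1}
$$

There are two standard ways to ask whether (1) is optimal.

* The **tensor rank** $\mathbf R(\operatorname{per}_n)$ is the least number of products needed when each product has one linear factor in each row. It is the rank of the tensor $\sum_\sigma e_{\sigma(1)}\otimes\cdots\otimes e_{\sigma(n)}$.
* The **product rank**, or Chow rank, $\operatorname{pr}(\operatorname{per}_n)$ allows products of $n$ arbitrary linear forms in the $n^2$ variables. It is the least top fan-in of a homogeneous depth-three circuit.

Thus $\operatorname{pr}(\operatorname{per}_n)\le\mathbf R(\operatorname{per}_n)\le2^{n-1}$.

### Previous results

The partial derivative method of Nisan and Wigderson [17] bounds both ranks below by $\binom n{\lfloor n/2\rfloor}=\Theta(2^n/\sqrt n)$. See also Derksen [8] and Houston, Goucher and Johnston [14]. To my knowledge, this order of growth had not been improved for either rank over $\mathbb C$.

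Ilten and Teitler [15] showed that both ranks equal $4$ for $n=3$. Han, Ju and Kim [12] proved $\mathbf R(\operatorname{per}_4)=8$ and the lower bounds $15,29,55$ for $n=5,6,7$. Over $\mathbb F_2$, where (1) is unavailable, Ragel [19] recently showed by a counting argument that the tensor rank is $2^n-n$.

A preprint of Xu and Gnang [22] asserts that (1) is optimal for tensor rank, but its key Lemma 4.1 is false. That lemma says that the terms of any nonminimal decomposition can be made linearly dependent by row-wise linear maps preserving their sum. Maps of this kind that preserve the permanent are invertible. The three independent terms of
$$\operatorname{per}_2=(x_{11}+x_{12})(x_{21}+x_{22})-x_{11}x_{21}-x_{12}x_{22}$$
are therefore a counterexample.

### New results

**Theorem A.** *Over every field of characteristic other than two, $\mathbf R(\operatorname{per}_n)=2^{n-1}$. For $n\ge3$, every tensor decomposition with $2^{n-1}$ terms is (1) for some $t$, up to the order of the terms.*

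**Theorem B.** *Over every field of characteristic zero, $\operatorname{pr}(\operatorname{per}_n)=(1-o(1))\,2^{n-1}$.*

The lower bound in Theorem A is a special case of a result on monomials. For $a=(a_0,\dots,a_r)$ with $|a|=d$, let $T_a$ be the sum of all tensors $e_{i_1}\otimes\cdots\otimes e_{i_d}$ in which each index $i$ occurs exactly $a_i$ times. Over $\mathbb C$ this is, up to scale, the symmetric tensor of $x_0^{a_0}\cdots x_r^{a_r}$. The permanent is $T_{(1,\dots,1)}$, and $W_d=T_{(1,d-1)}$ is the $W$-state.

**Theorem C.** *The following hold over $\mathbb C$.*

1. *If $1\le a_0\le\dots\le a_r$, then $\mathbf R(T_a)=\prod_{i=1}^r(a_i+1)$.*
2. *If $d_1,\dots,d_p\ge3$, then, as a tensor of order $d_1+\dots+d_p$,*
$$\mathbf R(W_{d_1}\otimes\cdots\otimes W_{d_p})=2^{p-1}(d_1+\dots+d_p-2p+2).$$

*Both lower bounds hold over every field.*

The value in part 1 is the Waring rank of the monomial, found by Carlini, Catalisano and Geramita [5]. Hence every monomial satisfies Comon's conjecture that tensor rank equals Waring rank. Earlier results include the two-variable case [6] and partially symmetric variants [10].

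The upper bound in part 2 is due to Canino, Casarotti and Santarsiero [4], extending [1]. Chen and Friedland [7] proved equality for $W_3\otimes W_3$.

I do not determine the exact product rank, and none of these results is a claim about border rank.

### Method

The starting point is an idea used for Hankel tensors by Li [16, §5], who adapts it from Holden [13]. One attaches to a decomposition a commutative algebra with one factor for each term. Each tensor factor gives a subspace containing a unit. The growth of products of these subspaces then bounds the number of terms.

We replace the Kneser-type growth estimate used there by one that can gain many dimensions at each step (Lemma 1). For Theorem B, each term contributes the algebra $\mathbb C[z_1,\dots,z_n]/(z_i^2)$ in place of $\mathbb C$, and multiplication by a unit is replaced by a balanced family of quadrics.

Other borrowed ideas are the monomial count of [5], the use of apolar quadrics as in Ranestad and Schreyer [20], the scaling method of Barthe [2] and Forster [9], and the raising and lowering operators of Sperner theory [18]. All lower bounds are proved in full below.

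## 2. A growth lemma

Rank cannot increase under field extension, so for lower bounds we may assume that the field $K$ is infinite. Fix a decomposition
$$T=\sum_{\ell=1}^Rv_{\ell1}\otimes\cdots\otimes v_{\ell d}\in V_1\otimes\cdots\otimes V_d$$
with all $v_{\ell k}\ne0$.

Give $K^R$ the coordinatewise product. For $f\in V_k^*$, put $\hat f=(f(v_{\ell k}))_\ell\in K^R$. Define
$$N_0=K\cdot(1,\dots,1),\qquad N_k=\operatorname{span}\{\hat fu:f\in V_k^*,\ u\in N_{k-1}\}.$$
Since row rank equals column rank,
$$\dim N_k=\dim\operatorname{span}\{v_{\ell1}\otimes\cdots\otimes v_{\ell k}:1\le\ell\le R\}\le R.\tag{2}$$
These dimensions do not change under field extension.

Let $M_k\subseteq V_{k+1}\otimes\cdots\otimes V_d$ be the span of all contractions of $T$ in its first $k$ factors. For $f\in V_k^*$ and $t\in M_{k-1}$, write $ft\in M_k$ for the contraction. The maps
$$\pi_k(u)=\sum_\ell u_\ell\,v_{\ell,k+1}\otimes\cdots\otimes v_{\ell d}$$
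satisfy $\pi_k(\hat fu)=f\,\pi_{k-1}(u)$. By induction, $\pi_k(N_k)=M_k$.

**Lemma 1.** *Let $y\in V_k^*$. Suppose a subspace $H\subseteq M_k$ contains $yM_{k-1}$, and contains $zt$ whenever $z\in V_k^*$, $t\in M_{k-1}$ and $yt=0$. Then*
$$\dim N_k-\dim N_{k-1}\ge\dim(M_k/H).$$

*Proof.* Since $K$ is infinite, we can choose $z\in V_k^*$ with $z(v_{\ell k})\ne0$ for all $\ell$. Then $\hat z$ is a unit. Put $N'=\{u\in N_{k-1}:\hat yu=0\}$.

Vectors in $\hat yN_{k-1}$ are supported where $\hat y$ is nonzero. Vectors in $\hat zN'$ are supported where $\hat y$ is zero. So the sum
$$N''=\hat yN_{k-1}\oplus\hat zN'\subseteq N_k$$
is direct, and rank–nullity gives $\dim N''=\dim N_{k-1}$.

We have $\pi_k(\hat yN_{k-1})=yM_{k-1}\subseteq H$. If $u\in N'$, then $y\,\pi_{k-1}(u)=0$, so $\pi_k(\hat zu)=z\,\pi_{k-1}(u)\in H$. Therefore $\pi_k$ induces a surjection $N_k/N''\to M_k/H$. ∎

## 3. Exact tensor ranks

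### Proof of Theorem C, part 1

Let $y_0,\dots,y_r$ be the basis dual to $e_0,\dots,e_r$. Contracting the first factor of $T_b$ with $y_i$ lowers $b_i$ by one if $b_i>0$, and gives zero otherwise. So for $T=T_a$, the space $M_k$ has basis
$$\{T_{a-c}:0\le c\le a,\ |c|=k\}.$$

Take $y=y_0$, and let $H$ be spanned by the basis vectors with $c_0\ge1$. Then $y_0M_{k-1}\subseteq H$. The kernel of $y_0$ on $M_{k-1}$ is spanned by the basis vectors with $c_0=a_0$. Since $a_0\ge1$, all their contractions lie in $H$. Lemma 1 gives
$$\dim N_k-\dim N_{k-1}\ge\#\{c:0\le c\le a,\ c_0=0,\ |c|=k\}.\tag{3}$$
Summing over $k\ge1$ and adding $\dim N_0=1$ gives $R\ge\prod_{i\ge1}(a_i+1)$.

For the upper bound we recall the known decomposition [3]:
$$T_a=\frac1{\prod_{i\ge1}(a_i+1)}\sum_\zeta\zeta_1\cdots\zeta_r\,(e_0+\zeta_1e_1+\dots+\zeta_re_r)^{\otimes d},$$
where $\zeta_i$ runs over the $(a_i+1)$-th roots of unity. To check it, note that the coefficient of $T_b$ on the right is $1$ if $b_i\equiv a_i\pmod{a_i+1}$ for all $i\ge1$, and is $0$ otherwise. If these congruences hold and $b\ne a$, then $b_0\le a_0-(a_i+1)<0$ for some $i$, which is impossible. ∎

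### Proof of Theorem A

Take $a=(1,\dots,1)$ with $n$ entries. Then (3) reads
$$\dim N_k-\dim N_{k-1}\ge\binom{n-1}k.$$
So $R\ge2^{n-1}$, and (1) attains this bound.

Now let $n\ge3$ and $R=2^{n-1}$. Every one of these inequalities must then be an equality. By (2), the matrices $v_{\ell1}v_{\ell2}^{\mathsf T}$ span a space of dimension
$$1+(n-1)+\binom{n-1}2=1+\binom n2.$$
Contracting the last $n-2$ factors shows that this span contains the space $F$ of symmetric matrices with zero diagonal. The space $F$ has dimension $\binom n2$ and contains no matrix of rank one.

The map $M\mapsto(M-M^{\mathsf T},\operatorname{diag}M)$ has kernel $F$. It therefore sends all the matrices $v_{\ell1}v_{\ell2}^{\mathsf T}$ to nonzero multiples of a single pair $(\Omega,D)$.

If $\Omega\ne0$, then every $v_{\ell1}$ lies in the two-dimensional column space of $\Omega$. This is impossible, because contracting the last $n-1$ factors shows that the $v_{\ell1}$ span $K^n$. Hence $\Omega=0$, and $v_{\ell1}$ is proportional to $v_{\ell2}$.

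The tensor is symmetric, so the same argument applies to any two factors. Thus the terms have the form $c_\ell v_\ell^{\otimes n}$, where the coordinatewise square of each $v_\ell$ is a nonzero multiple of $D$. Since the $v_\ell$ span $K^n$, the vector $D$ has no zero entry.

Normalize each $v_\ell$ to have first coordinate $1$, and put $t=v_1$. Then each $v_\ell$ equals $(\varepsilon_jt_j)_j$ for a sign vector with $\varepsilon_1=1$. The terms of a minimal decomposition are linearly independent. So each of the $2^{n-1}$ sign vectors occurs exactly once, and the coefficients must be those in (1). ∎

### Proof of Theorem C, part 2

Order the tensor factors in three stages. First take one factor from each $W_{d_j}$. Then take $d_j-2$ more from each. Finally take the $p$ remaining factors.

For $1\le c\le d-1$, the contractions of $W_d$ in $c$ factors span the plane with basis $T_{(1,d-1-c)},\,T_{(0,d-c)}$. So from the end of the first stage to the end of the second, $M_k$ is a tensor product of $p$ planes. In particular, $\dim N_p\ge\dim M_p=2^p$.

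Consider a step of the second stage that contracts the $c$-th factor of $W_{d_j}$, where $2\le c\le d_j-1$. Take $y=y_0$. Let $H\subseteq M_k$ be obtained by replacing the $j$-th plane with the line spanned by $T_{(0,d_j-c)}$.

In the $j$-th component, the image of $y_0$ is this line. Its kernel is spanned by $T_{(0,d_j-c+1)}$, whose contractions also lie on this line. So Lemma 1 applies and gives an increase of at least $2^{p-1}$. Therefore
$$R\ge2^p+2^{p-1}\sum_j(d_j-2).$$
This is the stated value. It is also an upper bound, by [4, Theorem 1.1] for $p\ge2$ and by part 1 for $p=1$. ∎

## 4. Products of arbitrary linear forms

We now prove Theorem B. The upper bound is (1). In characteristic zero, the coefficients of a decomposition generate a field that embeds in $\mathbb C$, so we work over $\mathbb C$. Throughout this section $n$ is sufficiently large and $b_k=\binom nk$.

### 4.1 Reduction to a single product

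Let $V$ be the space of linear forms in the $x_{ab}$. Let $\mathcal D$ be the graded ring of differential operators with constant coefficients, and let $\mathfrak a\subset\mathcal D$ be the annihilator of $\operatorname{per}_n$.

The derivatives of $\operatorname{per}_n$ of order $k$ have the subpermanents of size $n-k$ as a basis. Hence
$$\dim(\mathcal D/\mathfrak a)_k=b_k^2.\tag{4}$$
Let $P\subset\operatorname{Sym}^2V$ be the span of the $2\times2$ subpermanents, and put $Q=\mathfrak a_2$. An operator of order two kills $\operatorname{per}_n$ exactly when it kills all derivatives of order $n-2$. Thus $Q=(\operatorname{Sym}^2V/P)^*$.

Let $A=\mathbb C[z_1,\dots,z_n]/(z_1^2,\dots,z_n^2)$. It has basis $z_S=\prod_{i\in S}z_i$ for $S\subseteq[n]$, and $\dim A_k=b_k$. A product $G=L_1\cdots L_n$ of nonzero linear forms defines a graded algebra homomorphism
$$\varphi:\mathcal D\to A,\qquad\varphi(\partial)=\sum_i(\partial L_i)z_i\quad(\partial\in\mathcal D_1).$$
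By the Leibniz rule, if $\varphi(\theta)=\sum_Sc_Sz_S$, then $\theta G=\sum_Sc_S\prod_{i\notin S}L_i$. In particular, $\ker\varphi$ annihilates $G$. For $q\in\mathcal D_2$ we have
$$\varphi(q)=\sum_{i<j}q(L_iL_j)\,z_iz_j.\tag{5}$$

Fix $\tau\ge1$ and put
$$\mathcal K=\{k\text{ even}:|k-n/2|\le\tau\sqrt n\}.$$
All implied constants below depend only on $\tau$. By Stirling's formula, $b_k=\Theta(2^n/\sqrt n)$ for $k\in\mathcal K$.

The main estimate is an approximate linear-algebra version of the LYM inequality for antichains.

**Proposition 2.** *For every $G$ and every homogeneous ideal $U$ of the algebra $\varphi(\mathcal D)$,*
$$\sum_{k\in\mathcal K}\frac{\dim\big(U_k/\varphi(Q)U_{k-2}\big)}{b_k}\le1+O(n^{-1/4}).$$

*Proof of Theorem B from Proposition 2.* Suppose $\operatorname{per}_n=G_1+\dots+G_R$, with associated homomorphisms $\varphi_1,\dots,\varphi_R$. Put
$$J_0=\mathcal D,\qquad J_\ell=J_{\ell-1}\cap\ker\varphi_\ell.$$
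Then $J_R\subseteq\mathfrak a$. So $\mathcal D/\mathfrak a$ has a filtration with quotients $(J_{\ell-1}+\mathfrak a)/(J_\ell+\mathfrak a)$.

The surjection from $J_{\ell-1}$ onto the $\ell$-th quotient kills both $J_\ell$ and $QJ_{\ell-1}$. It therefore factors through $U^\ell/\varphi_\ell(Q)U^\ell$, where $U^\ell=\varphi_\ell(J_{\ell-1})$. By (4),
$$b_k^2\le\sum_{\ell=1}^R\dim\big(U^\ell_k/\varphi_\ell(Q)U^\ell_{k-2}\big).$$
Divide by $b_k$ and sum over $k\in\mathcal K$. Proposition 2 and Chebyshev's inequality give
$$R\,\big(1+O(n^{-1/4})\big)\ge\sum_{k\in\mathcal K}b_k\ge2^{n-1}-\frac{2^n}{4\tau^2}.$$
Thus $\liminf_n\operatorname{pr}(\operatorname{per}_n)/2^{n-1}\ge1-1/(2\tau^2)$. Now let $\tau\to\infty$. ∎

### 4.2 A balanced family of quadrics

We need one more property of the permanent.

**Lemma 3.** *For subspaces $W,W'\subseteq V$, the image of the product space $WW'$ in $\operatorname{Sym}^2V/P$ has dimension at least $\frac14\dim W\dim W'$.*

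*Proof.* The relations in $P$ identify quadratic monomials in disjoint pairs, up to sign. So the quotient has a basis such that every product of two variables maps to plus or minus a basis vector. Each basis vector arises from at most four ordered pairs of variables. This proves the claim when $W$ and $W'$ are spanned by variables.

In general, apply the substitution $x_{ab}\mapsto t^{na+b}x_{ab}$. It preserves $P$ and gives the variables distinct weights. In each of $W$ and $W'$, choose a basis whose members have distinct variables of lowest weight. After substitution and rescaling, the basis vectors tend to those variables as $t\to0$. The rank modulo $P$ of their pairwise products is constant for $t\ne0$ and cannot increase in the limit. ∎

Let $E$ be the set of two-element subsets of $[n]$, which we call edges. Give $A$ the Hermitian inner product in which the $z_S$ are orthonormal. Then $A_2=\mathbb C^E$.

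Rescaling the $L_i$ composes $\varphi$ with a graded automorphism of $A$. This does not affect Proposition 2.

**Lemma 4.** *For every $G$, at least one of the following holds.*

*(a) $\dim\varphi(\mathcal D)\le2^{n-\sqrt n/4}$.*

*(b) After rescaling the $L_i$, the space $\varphi(Q)$ contains a subspace of dimension $m=\Theta(n^2)$ whose orthogonal projector $\Gamma\in\mathbb C^{E\times E}$ satisfies*
$$\sum_{i=1}^n\Big(d_i-\frac{2m}n\Big)^2=O(n^{5/2}),\qquad\text{where }d_i=\sum_{e\ni i}\Gamma_{ee}.\tag{6}$$

*Proof.* For $I\subseteq[n]$, let $r(I)=\dim\operatorname{span}\{L_i:i\in I\}$. Choose a largest set $I$, possibly empty, with $r(I)\le|I|/8$. Put $s=|I|$ and $r=r(I)$.

*Step 1: the case $s>\sqrt n$.* The elements $\sum_{i\in I}(\partial L_i)z_i$ span a space of dimension $r$. The algebra they generate vanishes above degree $s$, so its dimension is at most
$$\binom{s+r}r\le4^r(4/3)^s\le2^{3s/4}.$$
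The first inequality comes from expanding $(\frac14+\frac34)^{s+r}=1$. The algebra $\varphi(\mathcal D)$ lies in the algebra generated by these elements and the $z_i$ with $i\notin I$. Hence $\dim\varphi(\mathcal D)\le2^{3s/4}2^{n-s}$, and (a) holds.

From now on assume $s\le\sqrt n$. Put $I'=[n]\setminus I$ and $\nu=n-s$. By maximality of $I$, every $J\subseteq I'$ satisfies $r(J)\ge|J|/8$. Set
$$h=\lfloor\nu/2\rfloor,\qquad\delta=\lfloor h/256\rfloor-1,\qquad m=\delta h.$$
Let $d^*\in\mathbb R^n$ equal $2m/\nu$ on $I'$ and $0$ on $I$.

Call a set $B$ of edges *independent* if the products $L_iL_j$, for $\{i,j\}\in B$, are linearly independent modulo $P$. Write $\deg_B\in\mathbb Z^n$ for its vector of vertex degrees.

*Step 2: for every $w\in\mathbb R^n$ there is an independent set $B$ with $|B|=m$ and*
$$\langle w,\deg_B\rangle\ge\langle w,d^*\rangle.\tag{7}$$

Relabel so that $I'=[\nu]$ and $w_1\ge\dots\ge w_\nu$. For $i\le h$, let $E_i$ be the set of edges contained in $[h]$ that meet $[i]$.

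Apply Lemma 3 to the spans of $L_1,\dots,L_i$ and of $L_1,\dots,L_h$, and discard the $i$ squares $L_1^2,\dots,L_i^2$. This shows that the products indexed by $E_i$ have rank at least $ih/256-i\ge\delta i$ modulo $P$.

Extending independent sets successively, we obtain independent sets $B_1\subseteq\dots\subseteq B_h=B$ with $B_i\subseteq E_i$ and $|B_i|=\delta i$. For $i\le h$,
$$\sum_{j\le i}\deg_B(j)\ge\delta i\ge\frac{2mi}\nu.$$
For $h\le i\le\nu$, the sum on the left equals $2m$. So on $[\nu]$ the partial sums of $\deg_B$ dominate those of $d^*$, and the totals agree. Summation by parts gives (7).

*Step 3: scaling.* By (5) and the identity $Q=(\operatorname{Sym}^2V/P)^*$, a set $B$ is independent exactly when the coordinate projection $\varphi(Q)\to\mathbb C^B$ is onto. So a generic $m\times|E|$ matrix $C$ with rows in $\varphi(Q)$ has a nonzero maximal minor $p_B$ for every independent $B$ of size $m$. Fix such a matrix.

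Let $C_w$ be obtained by multiplying column $\{i,j\}$ of $C$ by $\exp((w_i+w_j)/2)$. This is the effect of rescaling each $L_i$ by $\exp(w_i/2)$. Define
$$f(w)=\log\det(C_wC_w^*)-\langle w,d^*\rangle.$$
By Cauchy–Binet,
$$\det(C_wC_w^*)=\sum_{|B|=m}|p_B|^2\exp\langle w,\deg_B\rangle.$$
So (7) shows that $f$ is bounded below.

It follows that $\|\nabla f(w)\|\le1$ for some $w$. Indeed, for $\lambda>0$, a minimizer of $f+\lambda\|w\|^2$ satisfies
$$\|\nabla f(w)\|^2=4\lambda^2\|w\|^2\le4\lambda\,(f(0)-\inf f),$$
and we may take $\lambda$ small.

Fix such a $w$. Let $\Gamma$ be the orthogonal projector onto the row space of $C_w$, and let $c_e$ be the columns of $C_w$. Then
$$\frac{\partial}{\partial w_i}\log\det(C_wC_w^*)=\sum_{e\ni i}c_e^*(C_wC_w^*)^{-1}c_e=\sum_{e\ni i}\Gamma_{ee}=d_i.$$
Hence $\|d-d^*\|\le1$. Finally,
$$\sum_i\Big(d_i^*-\frac{2m}n\Big)^2=\frac{4m^2s}{\nu n}=O(n^{5/2}),$$
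which proves (6). ∎

### 4.3 Raising and lowering operators

Assume case (b) of Lemma 4, and let $q_1,\dots,q_m\in\varphi(Q)$ be an orthonormal basis of the subspace. Then
$$\Gamma_{ef}=\sum_uq_u(e)\overline{q_u(f)},\qquad\operatorname{tr}\Gamma=\sum_{e,f}|\Gamma_{ef}|^2=m.$$
View each $q_u$ as a multiplication operator on $A$, and define
$$X=\sum_uq_u^*q_u,\qquad Y=\sum_uq_uq_u^*.$$
Both operators are positive semidefinite and preserve degree.

We compute their entries in row $S$ and column $S'$, where $|S|=|S'|=k$. The entry of $X$ is the sum of $\Gamma_{T\setminus S',\,T\setminus S}$ over all $(k+2)$-sets $T\supseteq S\cup S'$. The entry of $Y$ is the sum of $\Gamma_{S\setminus T,\,S'\setminus T}$ over all $(k-2)$-sets $T\subseteq S\cap S'$.

Put $\sigma_i=-1$ for $i\in S$ and $\sigma_i=1$ otherwise. With the upper sign for $X$ and the lower sign for $Y$, the entries are:

* $\displaystyle\frac14\sum_{e=\{i,j\}}\Gamma_{ee}(1\pm\sigma_i)(1\pm\sigma_j)$, if $S=S'$;
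* $\displaystyle\frac12\sum_{p\ne i,j}\Gamma_{\{i,p\},\{j,p\}}(1\pm\sigma_p)$, if $S\setminus S'=\{i\}$ and $S'\setminus S=\{j\}$;
* $\Gamma_{ef}$, if $S\setminus S'=e$ and $S'\setminus S=f$ are edges;
* zero otherwise.

The mean eigenvalues of $X$ and $Y$ on $A_k$ are therefore
$$\xi_k=m\,\frac{(n-k)(n-k-1)}{n(n-1)},\qquad\eta_k=m\,\frac{k(k-1)}{n(n-1)}.$$
They satisfy
$$b_{k-2}\,\xi_{k-2}=b_k\,\eta_k,\qquad\xi_k-\eta_k=\frac{m(n-2k)}n.\tag{8}$$

Define operators $Z$ and $\Delta$ by requiring that, on each $A_k$,
$$Y=\eta_k\,\mathrm{Id}+Z,\qquad X=\xi_k\,\mathrm{Id}+Z+\Delta.$$
For an operator $M$ on $A$, write $\|M\|^2=2^{-n}\operatorname{tr}(M^*M)$.

**Lemma 5.** *We have $\|Z\|=O(n^{3/2})$ and $\|\Delta\|=O(n^{5/4})$.*

*Proof.* The quantity $\|M\|^2$ is the expected squared length of row $S$ of $M$, for a uniformly random $S\subseteq[n]$. For such an $S$, the $\sigma_i$ are independent uniform signs. The ordered pairs of distinct edges sharing a vertex are the pairs $(\{i,p\},\{j,p\})$ with $i,j,p$ distinct, each occurring once.

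On each $A_k$, subtracting the mean eigenvalue minimizes the Hilbert–Schmidt norm among all scalar shifts. So $\|Z\|\le\|Y-\frac m4\mathrm{Id}\|$. The diagonal entries of the latter operator are
$$-\frac14\sum_id_i\sigma_i+\frac14\sum_{e=\{i,j\}}\Gamma_{ee}\sigma_i\sigma_j.$$
Use orthogonality of products of signs on the diagonal, and Cauchy–Schwarz for the off-diagonal sums over $p$. This gives
$$\|Z\|^2\le\frac1{16}\sum_id_i^2+\frac1{16}\sum_e\Gamma_{ee}^2+n\sum_{e\ne f}|\Gamma_{ef}|^2.$$
By (6), $\sum_id_i^2=O(n^3)$. The other two terms are $O(nm)=O(n^3)$.

For $\Delta$, note that $n-2|S|=\sum_i\sigma_i$. By (8), its diagonal entries are $\frac12\sum_i(d_i-2m/n)\sigma_i$. Its entries of the second type are $\sum_p\Gamma_{\{i,p\},\{j,p\}}\sigma_p$, and all its other entries vanish.

For fixed $(i,j)$, an entry of the second type occurs in row $S$ with probability $1/4$, independently of the signs $\sigma_p$ with $p\ne i,j$. Hence
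$$\|\Delta\|^2=\frac14\sum_i\Big(d_i-\frac{2m}n\Big)^2+\frac14\sum_{i,j,p\text{ distinct}}|\Gamma_{\{i,p\},\{j,p\}}|^2.$$
The first term is $O(n^{5/2})$ by (6), and the second is at most $m/4$. ∎

### 4.4 Proof of Proposition 2

Put
$$g_k=\frac{\dim\big(U_k/\varphi(Q)U_{k-2}\big)}{b_k},\qquad g=\sum_{k\in\mathcal K}g_k.$$
In case (a) of Lemma 4 we have $g=O(\sqrt n\,2^{-\sqrt n/4})$, which suffices. Assume case (b).

Let $\Pi_k$ and $\Pi_k'$ be the orthogonal projectors onto $U_k$ and onto its subspace $\varphi(Q)U_{k-2}$. Each $q_u$ maps $U_{k-2}$ into the latter space. With $\|\cdot\|_{\mathrm{HS}}$ the unnormalized Hilbert–Schmidt norm, it follows that
$$\operatorname{tr}(\Pi_{k-2}X)=\sum_u\|\Pi_k'q_u\Pi_{k-2}\|_{\mathrm{HS}}^2\le\sum_u\|\Pi_k'q_u\|_{\mathrm{HS}}^2=\operatorname{tr}(\Pi_k'Y).\tag{9}$$
For $2\le k\le n-2$, define
$$\alpha_k=\frac{\operatorname{tr}(\Pi_kX)}{b_k\xi_k},\qquad\beta_k=\frac{\operatorname{tr}(\Pi_kY)}{b_k\eta_k}.$$
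Both lie in $[0,1]$, because the denominators are the traces of $X$ and $Y$ on $A_k$.

For a degree-preserving operator $M$, put $\|M\|_k^2=b_k^{-1}\operatorname{tr}(M^*M|_{A_k})$. If $\Pi$ is an orthogonal projector of rank $\gamma b_k$ in $A_k$, then Cauchy–Schwarz gives
$$|\operatorname{tr}(\Pi M)|\le b_k\sqrt\gamma\,\|M\|_k.\tag{10}$$

Let $k\in\mathcal K$. The projector $\Pi_k-\Pi_k'$ has rank $g_kb_k$. By (8), (9) and (10),
$$\beta_k-\alpha_{k-2}\ge\frac{\operatorname{tr}\big((\Pi_k-\Pi_k')Y\big)}{b_k\eta_k}\ge g_k-\sqrt{g_k}\,\frac{\|Z\|_k}{\eta_k}.$$
Also by (10),
$$|\beta_k-\alpha_k|\le\Big\|\frac Y{\eta_k}-\frac X{\xi_k}\Big\|_k\le\frac{\|\Delta\|_k}{\xi_k}+\frac{|\xi_k-\eta_k|}{\xi_k\eta_k}\,\|Z\|_k.$$

For $k\in\mathcal K$ we have $\xi_k,\eta_k=\Theta(n^2)$ and $|\xi_k-\eta_k|=O(n^{3/2})$. The sum of $\alpha_k-\alpha_{k-2}$ over $\mathcal K$ telescopes and is at most $1$. Combining the last two displays and summing over $\mathcal K$ gives
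$$g\le1+O(n^{-2})\sum_{k\in\mathcal K}\Big(\|\Delta\|_k+n^{-1/2}\|Z\|_k+\sqrt{g_k}\,\|Z\|_k\Big).\tag{11}$$

Since $b_k=\Theta(2^n/\sqrt n)$ on $\mathcal K$ and $|\mathcal K|=O(\sqrt n)$, every degree-preserving $M$ satisfies
$$\sum_{k\in\mathcal K}\|M\|_k^2=O(\sqrt n)\,\|M\|^2,\qquad\sum_{k\in\mathcal K}\|M\|_k=O(\sqrt n)\,\|M\|.$$
By Lemma 5 and Cauchy–Schwarz, the three sums in (11) are $O(n^{7/4})$, $O(n^{3/2})$ and $O(n^{7/4}\sqrt g)$, respectively. Therefore
$$g\le1+O(n^{-1/4})\,(1+\sqrt g).$$
Using $\sqrt g\le(1+g)/2$ and rearranging gives $g\le1+O(n^{-1/4})$. This proves Proposition 2, and with it Theorem B. ∎

**Remarks.** Theorem B also holds for sums of products of at most $n$ affine forms, as one sees by taking homogeneous parts of degree $n$. Replacing subpermanents by minors in Section 4 gives $\operatorname{pr}(\det_n)\ge(1-o(1))2^{n-1}$ in characteristic zero.

## References

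1. E. Ballico, A. Bernardi, M. Christandl, F. Gesmundo, *On the partially symmetric rank of tensor products of W-states and other symmetric tensors*, arXiv:1803.01623.
2. F. Barthe, *On a reverse form of the Brascamp–Lieb inequality*, Invent. Math. 134 (1998).
3. W. Buczyńska, J. Buczyński, Z. Teitler, *Waring decompositions of monomials*, J. Algebra 378 (2013).
4. S. Canino, A. Casarotti, P. Santarsiero, *A new bound on the rank of tensor product of W-states*, arXiv:2512.05828.
5. E. Carlini, M. V. Catalisano, A. V. Geramita, *The solution to the Waring problem for monomials and the sum of coprime monomials*, J. Algebra 370 (2012).
6. L. Chen, E. Chitambar, R. Duan, Z. Ji, A. Winter, *Tensor rank and stochastic entanglement catalysis for multipartite pure states*, arXiv:1003.3059.
7. L. Chen, S. Friedland, *The tensor rank of tensor product of two three-qubit W states is eight*, arXiv:1708.08578.
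8. H. Derksen, *On the nuclear norm and the singular value decomposition of tensors*, Found. Comput. Math. 16 (2016).
9. J. Forster, *A linear lower bound on the unbounded error probabilistic communication complexity*, J. Comput. System Sci. 65 (2002).
10. F. Gesmundo, A. Oneto, E. Ventura, *Partially symmetric variants of Comon's problem via simultaneous rank*, arXiv:1810.07679.
11. D. G. Glynn, *The permanent of a square matrix*, European J. Combin. 31 (2010).
12. J. I. Han, J.-H. Ju, Y. Kim, *Recursive Koszul flattenings of determinant and permanent tensors*, arXiv:2503.12032.
13. S. Holden, *Exact rank of complex Hankel tensors*, manuscript TR-14, Open Problems in Numerical Linear Algebra repository, 2026.
14. R. Houston, A. P. Goucher, N. Johnston, *A new formula for the determinant and bounds on its tensor and Waring ranks*, Combin. Probab. Comput. 33 (2024).
15. N. Ilten, Z. Teitler, *Product ranks of the 3×3 determinant and permanent*, Canad. Math. Bull. 59 (2016).
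16. J. Li, *Rank and border rank additivity of complex tensors with a Hankel summand*, arXiv:2610.24982.
17. N. Nisan, A. Wigderson, *Lower bounds on arithmetic circuits via partial derivatives*, Comput. Complexity 6 (1997).
18. R. A. Proctor, *Representations of sl(2,ℂ) on posets and the Sperner property*, SIAM J. Algebraic Discrete Methods 3 (1982).
19. I. Ragel, *The tensor rank of the $n\times n$ determinant over $\mathbb F_2$ is $2^n-n$*, arXiv:2612.14642.
20. K. Ranestad, F.-O. Schreyer, *On the rank of a symmetric form*, J. Algebra 346 (2011).
21. H. J. Ryser, *Combinatorial Mathematics*, Carus Mathematical Monographs 14, 1963.
22. R. Xu, E. Gnang, *On the Chow-rank of the permanent*, arXiv:2311.05890, version of January 2025.
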